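\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}
\newcommand\cB{\mathcal{B}}\newcommand\cC{\mathcal{C}}\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}\newcommand\cG{\mathcal{G}}\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}\newcommand\cL{\mathcal{L}}\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}\newcommand\cO{\mathcal{O}}\newcommand\cV{\mathcal{V}}
\newcommand\cX{\mathcal{X}}\newcommand\cY{\mathcal{Y}}
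\newcommand\frt{\mathfrak{t}}\newcommand\Four{\mathfrak{F}}
\newcommand\Conn{\textup{Conn}}\newcommand\Rep{\textup{Rep}}
\newcommand\Spec{\textup{Spec}\,}\newcommand\Cone{\textup{Cone}}
\newcommand\GL{\textup{GL}}\newcommand\SL{\textup{SL}}
\newcommand\dR{\textup{dR}}\newcommand\rk{\textup{rk}\,}

\title[Stokes phenomenon of wild local systems]{Stokes phenomenon of wildly ramified\\ $\ell$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Stokes data to $\ell$-adic $G$-local systems on $\GG_m$ in characteristic $p$ which are tame at $0$ and have homogeneous wild ramification of slope $d/m$ at $\infty$. More precisely, we lift them fully faithfully to complex $G$-connections with the corresponding irregular class and the same monodromy at $0$. This is a wild counterpart of Grothendieck's specialization theorem. It holds for every reductive group $G$, and in the isoclinic case for every $p\nmid dm$. Physical rigidity and the obstructions in the Deligne--Simpson problem therefore pass from characteristic zero to characteristic $p$. In particular, we prove the rigidity conjecture of Heinloth--Ng\^o--Yun for arbitrary tame monodromy when $p$ does not divide the order of the Weyl group.
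\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Wild local systems and Stokes data}
Kloosterman sheaves are the basic examples of wildly ramified $\ell$-adic local systems. Heinloth, Ng\^o and Yun constructed them for reductive groups \cite{HNY}, and many relatives have been found since, for instance in \cite{Yun}. Their de Rham analogues can be studied by topology, because an irregular $G$-connection is equivalent to its Stokes data. Hohl and Jakob \cite{HJ} used this, together with the braid varieties of \cite{BBMY}, to prove that Kloosterman and Airy connections are physically rigid.

Tame local systems in characteristic $p$ also have a topological description. By Grothendieck's specialization theorem they lift to characteristic zero, where they are given by finitely many monodromy matrices. Wild local systems are not covered by this theorem, and in characteristic $p$ there are no sectors on which to define Stokes matrices. We show that, for homogeneous wild ramification, Stokes data exist nevertheless.

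Let $k=\overline\FF_p$, let $R$ be its ring of Witt vectors, and fix $R\subset\CC$ and $\overline\QQ_\ell\cong\CC$. Let $G$ be a connected reductive group with maximal torus $T$ and Weyl group $W$. Let $\nu=d/m>0$ be in lowest terms, and let $\bar A\in X_*(T)\otimes k$. A $G$-local system $\rho\colon\pi_1(\GG_{m,k})\to G(\overline\QQ_\ell)$ has \emph{wild type} $\bar Ax^\nu$ if it is tame at $0$ and wild inertia at $\infty$ acts as it does on the $T$-valued Artin--Schreier sheaf $\cL_\psi(\bar Ax^\nu)$. We call the type \emph{isoclinic} if $\bar A$ has trivial stabilizer in $W$.

A lift $A\in X_*(T)\otimes R$ of $\bar A$ is \emph{good} if $w\bar A=\zeta\bar A$ implies $wA=\zeta A$, for all $w\in W$ and $\zeta\in\mu_m$. For $p\nmid m$, a good lift exists if the type is isoclinic, if $p\nmid|W|$, or if $G=\GL_n$. Let $T_A\subset T$ be the smallest subtorus whose Lie algebra contains $A$.

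\begin{theorem}[see Theorem \ref{thm:G}]\label{thm:main}
Assume $p\nmid dm$, and let $A$ be a good lift of $\bar A$. There is a fully faithful functor $\rho\mapsto\nabla(\rho)$ from $G$-local systems of wild type $\bar Ax^\nu$ to $G$-connections on $\GG_{m,\CC}$ which are regular singular at $0$ and have irregular class $Ax^\nu$ at $\infty$. It has the following properties.
\begin{enumerate}
\item The monodromies of $\rho$ and $\nabla(\rho)$ at $0$ are conjugate in $G$.
\item In every representation of $G$, the formal type of $\nabla(\rho)$ at $\infty$ corresponds to the local monodromy of $\rho$ at $\infty$.
\item The differential Galois group of $\nabla(\rho)$ is the Zariski closure of the group generated by $T_A$ and the image of $\rho$.
\end{enumerate}
\end{theorem}

Thus $\rho$ has Stokes data, namely those of $\nabla(\rho)$, and they determine it. We do not assume that $\rho$ is rigid, irreducible or defined over a finite field, nor that $p$ is large. The torus in (3) cannot be omitted. For $p=2$, the Kloosterman sheaf of rank $7$ has monodromy group $G_2$ \cite{KaGKM}, whereas its lift has differential Galois group $\SL_7$.

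\subsection{Physical rigidity}
Theorem \ref{thm:main} turns uniqueness theorems for connections into uniqueness theorems for $\ell$-adic sheaves. Let $G$ be simple, with Coxeter number $h$.

\begin{theorem}[see Corollary \ref{cor:rigid}]\label{thm:introrigid}
Let $p\nmid dm$. A $G$-local system of a given isoclinic wild type $\bar Ax^\nu$ is determined up to isomorphism by the class $C$ of its monodromy at $0$ in each of the following cases.
\begin{enumerate}
\item $\nu=1/h$ and $C$ is arbitrary.
\item $\nu=1/m$, where $m$ is the order of a regular elliptic $w\in W$, and $C$ is Lusztig's unipotent class $C_w$.
\item $\nu=(h+1)/h$ and $C=\{1\}$.
\item $G$ is exceptional and $(\nu,C)$ is one of the cohomologically rigid elliptic pairs of \cite{KW}.
\end{enumerate}
\end{theorem}

For $p\nmid|W|$, case (1) proves \cite[Conjecture 7.1]{HNY} for simple groups and arbitrary tame monodromy. Xu and Yi \cite{XY} recently proved this conjecture for $p\nmid|W|$ and unipotent monodromy at $0$. They use Frobenius structures and crystalline companions, which play no role here.

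\subsection{The Deligne--Simpson problem}
By work of Jakob--Yun \cite{JY} and Kamgarpour--Whitbread \cite{KW}, the unipotent classes occurring at $0$ in isoclinic $G$-connections of slope $\nu$ are those whose closure contains an explicit class $C_\nu$. We obtain the same obstruction in positive characteristic.

\begin{theorem}[see Corollary \ref{cor:DS}]
Let $p\nmid dm$. If a $G$-local system of isoclinic wild type $\bar Ax^\nu$ has unipotent monodromy in the class $C$ at $0$, then $C_\nu\subset\overline C$. Conversely, every such class occurs for almost all $\ell$ and, given $\ell$, for almost all $p$.
\end{theorem}

Both \cite{JY} and \cite{KW} ask for $\ell$-adic counterparts of their rigid connections. For homogeneous irregular classes and large $p$, the converse provides them.

\subsection{Method and earlier work}
A sheaf with exponents $cx$ at $\infty$ is the Fourier transform of a tame sheaf singular at the points $c$. One can lift this tame sheaf and transform back over $\CC$. Katz combined Fourier transform and tame specialization in this way to compare monodromy groups with differential Galois groups for large $p$ \cite[Ch.~14]{KaESDE}. The underlying convolution category is studied in \cite[Ch.~12]{KaESDE}, \cite{KKP} and \cite{FJ}. A different bridge between the two theories, through $p$-adic analytic sheaves, is due to Ramero \cite{Ra}.

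To treat $G$-local systems we need a tensor functor, and for fixed $p$ there is an obstruction: $\cL_\psi(x)^{\otimes p}$ is trivial, while the connection with exponent $px$ is not. On the tame side, singular points of convolutions collide modulo $p$. We therefore grade the fibre at $\infty$ by exponents in $R$, and use the grading to unfold each singular point into a cluster of points in characteristic zero. The main step is to prove that unfolding commutes with convolution. It uses patching in the style of \cite{Ha} and a relative form of the Thom--Sebastiani arguments of Deligne, Fu and Illusie \cite{Fu,Il2}.

Homogeneity is what makes the Fourier transform tame. We do not treat wild types with lower order terms, other curves, or primes dividing $dm$.

\subsection{Organization of the paper}
Section \ref{s:setting} introduces graded local systems. In Section \ref{s:unfold} we unfold their Fourier transforms and study convolution. Section \ref{s:lift} constructs the lifting functor and proves Theorem \ref{thm:main}. Section \ref{s:rigid} contains the applications.

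\section{Setting and notation}\label{s:setting}

\subsection{Fields and coefficients}
We keep $k$ and $R\subset\CC$, write $a\mapsto\bar a$ for reduction, and put $S=\Spec R$. Fix $\ell\ne p$, an isomorphism $\iota$ from $E=\overline\QQ_\ell$ to $\CC$, and a nontrivial character $\psi\colon\FF_p\to E^\times$. Let $\cO$ be the ring of integers in a finite extension of $\QQ_\ell(\mu_p)$, which we enlarge when necessary. Constructions involving strict henselizations are made modulo powers of the maximal ideal of $\cO$, and we then pass to the limit. Throughout, $\nu=d/m$ is in lowest terms and $p\nmid dm$.

\subsection{Tame local systems and connections}
Put $\Delta=\varprojlim_{p\nmid n}\mu_n$. By Abhyankar's lemma \cite[XIII]{SGA1}, this is the fundamental group of $\GG_{m,S}$ and the tame fundamental group of $\GG_{m,k}$. A tame local system $\cK$ on $\GG_{m,k}$ thus extends over $S$, and via $\iota$ it defines a regular singular connection $\cK^\dR$ on $\GG_{m,\CC}$. The positive loop gives a generator of $\Delta$, which we use to define monodromy at $0$.

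Let $\Conn$ be the category of algebraic connections on $\GG_{m,\CC}$ which are regular singular at $0$. We write $\cE^q$ for the rank one connection $\mathrm d+\mathrm dq$. A $G$-connection has irregular class $Ax^\nu$ if, formally at $\infty$ and after ramification, it is equivalent to $\mathrm d+\mathrm d(Ax^\nu)$ plus logarithmic terms.

\subsection{Graded local systems}
Let $\bar\eta$ be a geometric generic point of the henselization of $\PP^1_k$ at $\infty$. Let $I\supset P$ be the inertia and wild inertia groups there. Write $x=u^m$, and define a surjection $\theta\colon I\to\mu_m\subset R^\times$ by $\theta(\sigma)=\sigma(u^d)/u^d$. For $c\in k$, let $\psi_c$ be the character by which $P$ acts on $\cL_\psi(cu^d)$. The map $c\mapsto\psi_c$ is an injective homomorphism, and
\begin{equation}\label{eq:conj}
\psi_c(\sigma^{-1}\tau\sigma)=\psi_{\theta(\sigma)c}(\tau)\qquad(\sigma\in I,\ \tau\in P).
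\end{equation}

\begin{defn}
An object of $\cC_\nu(\cO)$ is a lisse sheaf $\cF$ of free $\cO$-modules on $\GG_{m,k}$, tame at $0$, together with a grading $F=\bigoplus_{a\in R}F_a$ of its fibre at $\bar\eta$. We require that $P$ acts on $F_a$ through $\psi_{\bar a}$, and that $\sigma F_a=F_{\theta(\sigma)a}$ for $\sigma\in I$. Morphisms preserve the gradings. We obtain $\cC_\nu$ by inverting $\ell$ and taking the union over all $\cO$.
\end{defn}

With the tensor product grading, $\cC_\nu$ is a Tannakian category over $E$. The subobjects of $\cF$ are its lisse subsheaves with graded fibre.

The \emph{standard objects} of $\cC_\nu$ are the tame local systems $\cK$, placed in degree $0$, and the sheaves
\[\cX=[m]_*\big(\cL_\psi(\bar au^d)\otimes\cK\big)\qquad(0\ne a\in R),\]
with the grading induced from degree $a$. For the latter we put $\cX^\dR=[m]_*(\cE^{au^d}\otimes\cK^\dR)$. As a graded $I$-module, the fibre of any object of $\cC_\nu$ is a direct sum of fibres of standard objects. To see this, group the $F_a$ by $\mu_m$-orbits.

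\section{Unfolding and convolution}\label{s:unfold}
In this section $\nu=1$, and we call the coordinate $z$ instead of $x$.

\subsection{Convolution and germs}
Let $B$ be $S$, $\Spec k$ or $\Spec\CC$, and let $\pi\colon\AA^1_B\to B$ be the line with coordinate $t$. Convolution is $K*K'=Rs_!(K\boxtimes K')$, where $s$ is the sum map. It descends to the Verdier quotient
\[\overline D(B)=D^b_c(\AA^1_B,\cO)\big/\pi^*D^b_c(B,\cO),\]
since $\pi^*C*K=\pi^*(C\otimes R\pi_!K)$. By base change, the restriction functors from $\overline D(S)$ to the two fibres are symmetric monoidal. The functor $\pi^*$ is fully faithful. Hence $\overline D(B)$ is equivalent to the full subcategory of complexes killed by $R\pi_*$, in which $K$ is represented by $\Cone(\pi^*R\pi_*K\to K)$.

For $c\in k$, let $D_c$ be the strict henselization of $\AA^1_S$ at the point $c$ of the special fibre. For a complex $K$ on $D_c$, or on its special fibre $D_{c,k}$, regard the stalk $K_c=R\Gamma(K)$ as a constant complex and put
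\[\phi_cK=\Cone(K_c\to K).\]
This is functorial, commutes with restriction to $D_{c,k}$, and kills constant complexes.

By a $\Delta$-module we mean a continuous representation $M$ on a finite free $\cO$-module. For $a\in R$ it defines a lisse sheaf off the section $t=a$, whose extension by zero we denote by $j_{a!}M$. We use the same notation over $k$ and for germs. By Abhyankar's lemma, every lisse sheaf of free modules on $D_{\bar a}\setminus\{t=a\}$ comes from a $\Delta$-module.

\subsection{Fourier transforms}
The functor $\Four(K)=R\mathrm{pr}_{z!}(K\otimes\cL_\psi(tz))|_{\GG_m}$ is a symmetric monoidal equivalence from $\overline D(k)$ to $D^b_c(\GG_{m,k},\cO)$ \cite[\S1.2]{La}.

Let $Q$ be a complex on $\AA^n_k$, where $n=1$ or $2$, and let $f$ be the sum of the coordinates. For a closed point $y$, put
\[\Psi_y(Q)=R\Gamma\big((\AA^n\times\PP^1)_{(y,\infty)}\times_{\PP^1_{(\infty)}}\bar\eta,\ Q\otimes\cL_\psi(zf)\big).\]
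This is a functor of the germ of $Q$ at $y$. Forgetting supports and restricting gives a map
\[r_y\colon R\Gamma_c\big(\AA^n_{\bar\eta},Q\otimes\cL_\psi(zf)\big)\to\Psi_y(Q).\]

A constructible sheaf $\cG$ on $\AA^1_k$ with free stalks is called \emph{tame acyclic} if it is tame at all points of $\PP^1$, if $R\Gamma(\AA^1_k,\cG)=0$, and if each $\phi_c\cG$ has the form $j_{c!}M_c$ for a $\Delta$-module $M_c$.

\begin{prop}[Laumon]\label{prop:laumon}
The functor $\cG\mapsto\cF=\Four(\cG[1])$ is an equivalence from tame acyclic sheaves to lisse sheaves of free modules on $\GG_{m,k}$ which are tame at $0$ and on whose fibre $F$ the group $P$ acts through the characters $\psi_c$. Moreover:
\begin{enumerate}
\item The functor $\Psi_c$ kills constant germs, and the maps $r_c$ induce an isomorphism $F\cong\bigoplus_c\Psi_c(j_{c!}M_c)[1]$. This is the $P$-isotypic decomposition.
\item The functor $M\mapsto\Psi_c(j_{c!}M)[1]$ from $\Delta$-modules to $I$-modules is fully faithful.
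\end{enumerate}
\end{prop}

\begin{proof}
Over $E$, the equivalence and (1) are the stationary phase principle \cite[\S\S2.3--2.4]{La}. The vanishing cycle arguments there also apply over $\cO$, and it remains to check freeness.

Let $j\colon\GG_m\to\AA^1$ be the inclusion. The stalks of the sheaf attached to $\cF$ are the groups $H^1_c(\AA^1,Rj_*\cF\otimes\cL_\psi(-tz))$. The other cohomology groups vanish, also after reduction to the residue field of $\cO$, so these stalks are free. The reduction is perverse up to a shift, so it has no punctual sections. This gives the freeness of $M_c$. In the same way, the stalks $H^1_c(\AA^1,\cG\otimes\cL_\psi(tz))$ of $\cF$ are free.

For (2), apply the equivalence and (1) to $j_{c!}M$. Its transform is $\cL_\psi(cz)$ times a tame local system, and restriction to $I$ is fully faithful on such sheaves.
\end{proof}

Consequently, an object of $\cC_1(\cO)$ is the same as a tame acyclic sheaf together with decompositions of $\Delta$-modules
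\begin{equation}\label{eq:dec}
M_c=\bigoplus_{a\in R,\ \bar a=c}M_a\qquad(c\in k).
\end{equation}

We also use the complex version. Let $\textup{Sh}_0$ be the abelian category of constructible sheaves of complex vector spaces on the complex line with vanishing cohomology. Its objects have no punctual sections, so the generic stalk is a faithful exact functor. For $\cG\in\textup{Sh}_0$, take the regular holonomic $\mathcal D$-module of $\cG[1]$, apply the Fourier transform with kernel $\cE^{tz}$, and restrict to $\GG_m$. Call the result $\Four_\CC(\cG)$. The following facts are standard; see \cite{Mal}, \cite[Ch.~12]{KaESDE}, \cite[\S2.3]{KKP} and \cite{BE}.

\begin{prop}\label{prop:complex}
The functor $\Four_\CC$ is an equivalence from $\textup{Sh}_0$ to the full subcategory of $\Conn$ of objects whose exponents at $\infty$ have the form $az$ with $a\in\CC$. It takes convolution of the shifted sheaves, modulo constants, to tensor product. The regular part of $\Four_\CC(\cG)$ at $\infty$ is a functor of the germ of $\cG$ at $0$ modulo constant germs.
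\end{prop}

\subsection{Patching}
Let $\Sigma\subset R$ be finite, let $\Sigma_c=\{a\in\Sigma\mid\bar a=c\}$, and let $U\subset\AA^1_S$ be the complement of the sections in $\Sigma$. Fix a geometric generic point $\xi_c$ of $D_{c,k}$. The roots of the functions $t-a$ define a homomorphism
\[\kappa_c\colon\pi_1(U\times_{\AA^1_S}D_c,\xi_c)\to\Delta^{\Sigma_c}.\]
It is surjective, because the $t-a$ are distinct primes of a regular local ring. On the inertia group of $U_k$ at $c$, it is the tame character followed by the diagonal. A lisse sheaf on $U$ is \emph{Kummer} if, for every $c$, the action on its fibre at $\xi_c$ factors through $\kappa_c$.

\begin{lemma}\label{lem:patch}
Restriction to $U_k$ is an equivalence from Kummer sheaves to tame lisse sheaves on $U_k$ equipped with the following data: for each $c$ with $\Sigma_c\ne\emptyset$, a continuous action of $\Delta^{\Sigma_c}$ on the fibre at $\xi_c$ whose restriction to the diagonal is the local monodromy.
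\end{lemma}

\begin{proof}
It suffices to treat finite \'etale covers. For $p\nmid n$, let $\cY_n\to\PP^1_S$ be the fibre product of the $n$-th root stacks along the individual sections in $\Sigma\cup\{\infty\}$. It is a Deligne--Mumford stack, proper over $S$, and contains $U$. Over $D_c$ it is the quotient by $\mu_n^{\Sigma_c}$ of the strictly local scheme
\[\Spec\cO_{D_c}[y_a\mid a\in\Sigma_c]\big/\big(y_a^n-(t-a)\big).\]
So its finite \'etale covers over $D_c$ are the finite $\mu_n^{\Sigma_c}$-sets, and the same holds over $D_{c,k}$.

The map $D_c\to\PP^1_S$ is pro-\'etale and is an isomorphism over the union of the sections in $\Sigma_c$. Hence covers of $\cY_n$ are obtained by gluing covers over $U$, over the $D_c$, and over the strict henselization at $\infty$. At $\infty$, every cover of $U$ is of Kummer type by Abhyankar's lemma.

As $n$ varies, covers of $\cY_n$ are therefore the Kummer covers of $U$. Likewise, covers of the special fibres $\cY_{n,k}$ are the tame covers of $U_k$ with the stated actions. The two categories agree by Grothendieck's existence theorem for proper stacks \cite[Theorem 1.4]{Ol}.
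\end{proof}

\subsection{Unfolded sheaves}
\begin{defn}
A constructible sheaf $\cG$ on $\AA^1_S$ with free stalks is \emph{unfolded} if it is lisse outside finitely many sections, if $R\Gamma(\AA^1_k,\cG)=0$, and if for every $c\in k$ there are $\Delta$-modules $M_a$ with
\[\phi_c\cG\cong\bigoplus_{\bar a=c}j_{a!}M_a.\]
\end{defn}

For $a\ne b$ there is no nonzero map $j_{a!}M\to j_{b!}M'$ on $D_c$. Indeed, at the generic point of the section $b$ the source is lisse and the target vanishes. So the decomposition is unique, and all morphisms preserve it.

The sheaves $j_{a!}M$ are universally locally acyclic (ULA) over $S$, and hence so is $\cG$. It is also tame along $\infty$. Therefore $R\pi_!\cG$ and $R\pi_*\cG$ are constant on $S$ and commute with base change \cite[Th.~finitude, Appendice]{SGA45}. In particular $R\pi_*\cG=0$, and the complex fibre $\cG_\CC$ defines an object of $\textup{Sh}_0$.

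\begin{prop}\label{prop:unfold}
The functor $\cG\mapsto(\cG_k,(M_a))$ is an equivalence from unfolded sheaves to tame acyclic sheaves with decompositions \eqref{eq:dec}. Hence unfolded sheaves are equivalent to $\cC_1(\cO)$.
\end{prop}

\begin{proof}
We first describe the germ of an unfolded sheaf on $D_c$. Let $N$ be its fibre at $\xi_c$, and put $N_0=\cG_c$, so that $N/N_0=\bigoplus M_a$. Let $\cG^a\subset\cG|_{D_c}$ be the preimage of $j_{a!}M_a$. It is lisse off the section $a$, where it is given by the $\Delta$-module $N^a\subset N$, the preimage of $M_a$. On the section it is constant with fibre $N_0$. Moreover, $\cG|_{D_c}$ is the amalgamated sum of the $\cG^a$ along the constant sheaf $N_0$.

It follows that $\cG|_U$ is Kummer. The $a$-th factor of $\Delta^{\Sigma_c}$ acts on $N^a$ by the given action, and trivially on $N^b$ for $b\ne a$. In particular, $\cG_k$ is tame acyclic.

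This description uses only the $\Delta$-module $N$, the submodule $N_0\subset N^\Delta$, and the decomposition of $N/N_0$. That is, it uses only the germ of $\cG_k$ and \eqref{eq:dec}. Conversely, the same amalgamated sum builds a germ on $D_c$ from any such data. So the functor is an equivalence on germs.

A sheaf on $\AA^1_S$ is glued from its restrictions to $U$ and to the $D_c$, and similarly over $k$. Lemma \ref{lem:patch} now gives the global equivalence.
\end{proof}

\subsection{Convolution of unfolded sheaves}
\begin{prop}\label{prop:conv}
Let $\cG,\cG'$ be unfolded sheaves, corresponding to $\cF,\cF'\in\cC_1(\cO)$. Then $\cG[1]*\cG'[1]\cong\cH[1]$ in $\overline D(S)$ for an unfolded sheaf $\cH$. The grading which $\cH$ induces on $\Four(\cH_k[1])=\cF\otimes\cF'$ is the tensor product grading.
\end{prop}

\begin{proof}
Put $Q=\cG\boxtimes\cG'$ and $K=Rs_!Q$. Let $\Sigma,\Sigma'$ be the sets of singular sections, and write $M_a,M'_b$ for the local modules.

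\emph{Step 1: localization.}
In the coordinates $(t_1,t_1+t_2)$, compactify $s$ to the projection $\bar s\colon X=\PP^1_S\times_S\AA^1_S\to\AA^1_S$, and extend $Q$ by zero.

We claim that $Q$ is ULA relative to $\bar s$ outside the sections $(t_1,t_2)=(a,b)\in\Sigma\times\Sigma'$. Where one factor is lisse, this holds because the other factor is ULA over $S$. The divisor $t_1=\infty$ meets no other singular divisor, and $Q$ is tame along it by Abhyankar's lemma. This proves the claim. In particular, $K$ has lisse cohomology outside the sections in $\Sigma+\Sigma'$.

For a closed point $y=(c_1,c_2)$ of the special fibre with sum $c$, let $s_y\colon X_{(y)}\to D_c$ be the induced map of strict henselizations. Put $\Phi_y(Q)=\phi_c(Rs_{y*}Q)$. This is a functor of the germ of $Q$ at $y$, and it vanishes if $Q$ is locally acyclic there. Restriction to the $X_{(y)}$ gives an isomorphism
\begin{equation}\label{eq:loc}
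\phi_cK\xrightarrow{\ \sim\ }\bigoplus_{s(y)=c}\Phi_y(Q).
\end{equation}
To check this at a geometric point $\tau$ of $D_c$, let $e\colon X\times(D_c)_{(\tau)}\to X\times D_c$ be the natural map, the products being taken over $\AA^1_S$. By proper base change, $(\phi_cK)_\tau$ is the cohomology of the closed fibre of $\bar s$ with coefficients in $\Cone(Q\to Re_*e^*Q)$. On that fibre the cone has stalks $\Phi_y(Q)_\tau$, and by the claim it has finite support. This proves \eqref{eq:loc}.

\emph{Step 2: the convolution is unfolded.}
The functor $\Phi_y$ kills the external product of a constant germ and a germ which is ULA over $S$. We may therefore replace the germ of $Q$ by $Q^\phi=\phi_{c_1}\cG\boxtimes\phi_{c_2}\cG'$, and obtain
\begin{equation}\label{eq:ab}
\phi_cK\cong\bigoplus_{\bar a+\bar b=c}\Phi_{(\bar a,\bar b)}\big(j_{a!}M_a\boxtimes j_{b!}M'_b\big).
\end{equation}

Apply Step 1 to the global sheaves $j_{a!}M_a$ and $j_{b!}M'_b$. It identifies the $(a,b)$-summand with $\phi_c(j_{a!}M_a*j_{b!}M'_b)$, and shows that this convolution is lisse off the section $a+b$. On that section, the convolution is the compactly supported direct image of a lisse sheaf on $\GG_{m,S}$, so it is constant. Hence the $(a,b)$-summand is the extension by zero of a lisse complex on $D_c\setminus\{t=a+b\}$.

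It follows that $K$ is ULA over $S$, and that $R\pi_*K$ is constant and commutes with base change. Put $\cH=\Cone(\pi^*R\pi_*K\to K)[1]$. Then $\phi_c\cH=\phi_cK[1]$. The special fibre $\cH_k$ has no cohomology and satisfies $\Four(\cH_k[1])=\cF\otimes\cF'$. So it is a tame acyclic sheaf by Proposition \ref{prop:laumon}.

Restricting \eqref{eq:ab} to $D_{c,k}$ shows that each of the lisse complexes above is a free module in degree $1$. Thus $\cH$ is a sheaf with free stalks on every $D_c$. It is lisse outside $\Sigma+\Sigma'$, and so it is unfolded.

\emph{Step 3: the grading.}
We must show that the $(a,b)$-summand of \eqref{eq:ab} corresponds to $F_a\otimes F'_b$. The functors $\Phi_y$ can also be formed over $k$. The base change maps from $S$ to $k$ are natural in the germ and compatible with \eqref{eq:loc}. Hence they are isomorphisms, and they respect \eqref{eq:ab}. So we may work over $k$.

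By the K\"unneth formula,
\[F\otimes F'[-2]=R\Gamma_c\big(\AA^2_{\bar\eta},Q\otimes\cL_\psi(z(t_1+t_2))\big)=R\Gamma_c\big(\AA^1_{\bar\eta},K\otimes\cL_\psi(zt)\big).\]
The map $r_y$ factors as
\[F\otimes F'[-2]\xrightarrow{\ r_c\ }\Psi_c(K)\longrightarrow\Psi_c(Rs_{y*}Q)=\Psi_c(\Phi_yQ)\xrightarrow{\ \beta_y\ }\Psi_y(Q).\]
Here $\beta_y$ is pullback along $s$ followed by the counit $s_y^*Rs_{y*}Q\to Q$. It is natural in the germ of $Q$. By Proposition \ref{prop:laumon}(1) and \eqref{eq:loc}, the first two arrows identify $F\otimes F'[-2]$ with $\bigoplus_y\Psi_c(\Phi_yQ)$.

On the other hand, by the K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Il1}, the cup product
\[\Psi_{c_1}(\cG)\otimes\Psi_{c_2}(\cG')\longrightarrow\Psi_y(Q)\]
is an isomorphism. It is natural in the two germs, and it carries $r_{c_1}\otimes r_{c_2}$ to $r_y$. Hence $\bigoplus_yr_y$ is an isomorphism, and so is each $\beta_y$.

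Replacing $Q$ by $Q^\phi$ changes neither the source nor the target of $\beta_y$. By naturality, $\beta_y$ therefore carries $\Psi_c$ of the $(a,b)$-summand onto
\[\Psi_y\big(j_{a!}M_a\boxtimes j_{b!}M'_b\big)=F_a\otimes F'_b[-2].\qedhere\]
\end{proof}

\section{The lifting functor}\label{s:lift}

\subsection{Slope one}
Since $R\pi_*\cG=0$, the shifts $\cG[1]$ of unfolded sheaves form a full subcategory of $\overline D(S)$. It contains the unit $\delta_0\cong j_{0!}\cO[1]$. By Propositions \ref{prop:unfold} and \ref{prop:conv}, it is closed under convolution and is equivalent to $\cC_1(\cO)$ as a symmetric monoidal category. We obtain a tensor functor
\[\nabla\colon\cC_1\to\Conn,\qquad\nabla\cF=\Four_\CC(\cG_\CC\otimes_\iota\CC),\]
where $\cG$ is the unfolded sheaf of $\cF$.

\begin{prop}\label{prop:one}
The functor $\nabla$ is exact and fully faithful, and its essential image is closed under subobjects.
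\end{prop}

\begin{proof}
We use $E$-coefficients and the notation from the proof of Proposition \ref{prop:unfold}. Put $\cV=\cG|_U$. The functor $\cF\mapsto\cV$ is exact, as one sees on $U_k$. Hence $\nabla$ is exact.

The topological fundamental group of $U(\CC)$ has dense image in $\pi_1(U)$. Indeed, $U$ is normal, so the fundamental group of its generic fibre surjects onto $\pi_1(U)$. A section $S\to U$ splits off the Galois part of that group, and this part maps trivially because $S$ is simply connected. Thus morphisms and subobjects of $\cV_\CC$ extend uniquely over $U$.

The sheaf $\cG$ embeds in the direct image of $\cV$. Its stalk at the generic point of the section $a$ is $\ker(N\to M_a)$, and its stalk at $c$ is the intersection of these kernels for $a\in\Sigma_c$. A morphism on the complex fibre preserves the former stalks. So it preserves the latter, and extends over $S$. With Proposition \ref{prop:complex}, this proves full faithfulness.

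A subconnection of $\nabla\cF$ corresponds to a subobject $\cG'\subset\cG_\CC$ in $\textup{Sh}_0$. Let $\cV'\subset\cV$ extend its generic part, and let $\cH\subset\cG$ consist of the sections which lie in $\cV'$ over $U$. Since $\cG_\CC/\cG'$ has no punctual sections, $\cH_\CC=\cG'$. For each $c$, let $N'_c\subset N$ be the fibre of $\cV'$ at $\xi_c$, and let $M'_a$ be its image in $M_a$. The vanishing of $\chi(\cG')$ gives $\rk\cV'=\sum_a\dim M'_a$.

Now $N'_c/(N'_c\cap N_0)\subset\bigoplus_{a\in\Sigma_c}M'_a$. The tame Euler characteristic formula therefore gives
\[\chi(\AA^1_k,\cH_k)=\rk\cV'-\sum_c\dim N'_c/(N'_c\cap N_0)\ \ge\ 0.\]
But $H^0(\cH_k)\subset H^0(\cG_k)=0$, and $H^2(\cH_k)=0$ because $\AA^1$ is affine. So $\cH_k$ has no cohomology, and all the inclusions above are equalities. Thus $\cH_k$ defines a graded subsheaf of $\cF$. Its unfolding has generic part $\cV'$, so $\nabla$ maps it to the given subconnection.
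\end{proof}

\subsection{Slope $1/m$}
Let $\zeta\in\mu_m\subset R^\times$ act by $(t,z)\mapsto(\zeta^{-1}t,\zeta z)$. The function $tz$ is invariant, so all the functors above commute with this action. By descent along $x=z^m$, the category of $\mu_m$-equivariant objects of $\cC_1$ is $\cC_{1/m}$, and similarly for connections. We obtain a tensor functor $\nabla\colon\cC_{1/m}\to\Conn$ which satisfies Proposition \ref{prop:one}.

For $\cF\in\cC_\nu$, let $h_0(\cF)$ be the dimension of the inertia invariants at $0$, and put $h_\infty(\cF)=\dim F_0^I$. For a connection, let $h_0$ and $h_\infty$ be the dimensions of the spaces of formal horizontal sections at $0$ and $\infty$.

\begin{lemma}\label{lem:local}
For $\nu=1/m$, we have $\nabla\cX\cong\cX^\dR$ for every standard object $\cX$. Moreover, $\nabla$ preserves $h_0$ and $h_\infty$.
\end{lemma}

\begin{proof}
Let $\cM$ be tame of rank one, and consider the equivariant sheaf $j_{0!}\cM(t^m)$. Substitute the invariant variable $v=tz$, so that $\cM(t^m)\cong\cM(v^m)\otimes\cM(x)^{-1}$. This shows that the Fourier transform is $\cM^{-1}$ over $k$ and $(\cM^{-1})^\dR$ over $\CC$, up to a constant one-dimensional factor. Hence $\nabla\cK\cong\cK^\dR$ for tame $\cK$ of rank one.

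An indecomposable tame $\cK$ is an iterated self-extension of a rank one object. Since $\nabla$ is exact and fully faithful, it takes this Jordan block to the Jordan block $\cK^\dR$.

In slope one, the object $\cL_\psi(\bar az)$ placed in degree $a$ has unfolded sheaf $j_{a!}\cO$. We have $j_{a!}\cO[1]\cong\delta_a$ in $\overline D(S)$, so this object is sent to $\cE^{az}$. The functor $[m]_*$ is induction to equivariant objects, so it commutes with $\nabla$. This proves the first assertion.

Let $\cG$ be the equivariant unfolded sheaf of $\cF$. Since $\cG_k$ has no cohomology, its Fourier transform on all of $\AA^1$ is the derived direct image from $\GG_m$. Taking the stalk at $z=0$ identifies the inertia invariants at $z=0$ with $H^1_c(\AA^1_k,\cG)$. The same argument over $\CC$ identifies the formal horizontal sections at $z=0$ with $H^1_c(\AA^1_\CC,\cG)$. These groups agree equivariantly, because $R\pi_!\cG$ is constant. Taking $\mu_m$-invariants gives the equality for $h_0$.

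Finally, let $M_0$ be the summand indexed by $0\in R$. The equivariant unfolded sheaf $j_{0!}M_0$ corresponds to a tame object $\cK$. By Proposition \ref{prop:laumon}, $F_0$ is the fibre of $\cK$. On the complex fibre, the germs of $\cG$ and $j_{0!}M_0$ at $t=0$ agree equivariantly modulo constant germs. By Proposition \ref{prop:complex}, the regular part of $\nabla\cF$ at $\infty$ is therefore that of $\nabla\cK=\cK^\dR$. This gives the equality for $h_\infty$.
\end{proof}

\subsection{Arbitrary slope}
\begin{theorem}\label{thm:tannaka}
For $p\nmid dm$, there is an exact, fully faithful tensor functor $\nabla\colon\cC_{d/m}\to\Conn$ whose essential image is closed under subobjects. For every $\cF$:
\begin{enumerate}
\item The monodromies of $\cF$ and $\nabla\cF$ at $0$ have the same Jordan form.
\item If the graded $I$-module $F$ is the fibre of a sum $\bigoplus\cX_i$ of standard objects, then $\nabla\cF\cong\bigoplus\cX_i^\dR$ over $\CC(\!(1/x)\!)$.
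\end{enumerate}
\end{theorem}

\begin{proof}
Consider $[d]\colon x\mapsto x^d$, and the algebra $\cB=[d]_*E$ in $\cC_{1/m}$, placed in degree $0$. Direct image identifies local systems with $\cB$-modules, compatibly with tensor products. The map $[d]$ does not change the wild inertia group, and it identifies the two characters $\theta$ on the smaller inertia group. So a grading of $F$ extends uniquely to the induced representation, and every graded $\cB$-module arises in this way. Thus $\cC_{d/m}$ is the category of $\cB$-modules in $\cC_{1/m}$.

We have $\cB=\bigoplus_{i=0}^{d-1}\cK^{\otimes i}$ for a tame $\cK$ of rank one and order $d$. The multiplication is given by a trivialization of $\cK^{\otimes d}$, and all trivializations give isomorphic algebras. By Lemma \ref{lem:local}, the algebra $\nabla\cB$ is therefore isomorphic to the direct image under $[d]$ of the trivial connection. Fix such an isomorphism.

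Passing to modules defines $\nabla$ on $\cC_{d/m}$, and the properties in Proposition \ref{prop:one} are inherited. By construction, $\nabla$ commutes with $[d]_*$ and $[d]^*$.

The numbers $h_0$ and $h_\infty$ are unchanged by $[d]_*$, so $\nabla$ preserves them. Every tame local system is a pullback under $[d]$, as one sees on Jordan blocks. Since $d$ and $m$ are coprime, base change shows that every standard object is the pullback of a standard object of slope $1/m$. Hence $\nabla\cX\cong\cX^\dR$ for all standard $\cX$, and
\[h_i(\cX^\vee\otimes\cF)=h_i\big((\cX^\dR)^\vee\otimes\nabla\cF\big)\qquad(i=0,\infty).\]

Let the tame factor of $\cX$ run through all Jordan blocks. For $i=0$ and tame $\cX$, these numbers count the Jordan blocks at $0$ of each size and eigenvalue. For $i=\infty$, they do the same for the part of exponent $a$ at $\infty$, for every $a\in R$. So all the blocks of $\cF$ occur in $\nabla\cF$ with the same multiplicities. A tensor functor preserves ranks, so there are no others.
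\end{proof}

\subsection{$G$-local systems}
We regard $G$ as a split group over $\ZZ$, and put $\frt_R=X_*(T)\otimes R$. For $\bar A\in X_*(T)\otimes k$, define $\rho_{\bar A}\colon P\to T(E)$ by
\[\lambda\circ\rho_{\bar A}=\psi_{\lambda(\bar A)}\qquad(\lambda\in X^*(T)).\]
A continuous $\rho\colon\pi_1(\GG_{m,k},\bar\eta)\to G(E)$ has wild type $\bar Ax^\nu$ if it is tame at $0$ and $\rho|_P$ is conjugate to $\rho_{\bar A}$. We always choose the representative with $\rho|_P=\rho_{\bar A}$.

\begin{lemma}\label{lem:good}
If the stabilizer of $\bar A$ in $W$ has order prime to $p$, or if $G=\GL_n$, then $\bar A$ has a good lift. If $A$ is a good lift, then every root vanishing on $\bar A$ vanishes on $A$.
\end{lemma}

\begin{proof}
In the first case, the group of pairs $(w,\zeta)$ with $w\bar A=\zeta\bar A$ has order prime to $p$. Average any lift over its action by $\zeta^{-1}w$. For $\GL_n$, take Teichm\"uller lifts of the entries. If $\alpha(\bar A)=0$, then the reflection $s_\alpha$ fixes $\bar A$. So it fixes $A$, and $\alpha(A)=0$.
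\end{proof}

Let $A$ be a good lift. For $V\in\Rep(G)$, let $V_a$ be the sum of the weight spaces $V_\lambda$ with $\lambda(A)=a$.

\begin{lemma}\label{lem:grading}
For $\rho$ of wild type $\bar Ax^\nu$, these gradings define an exact tensor functor $\Rep(G)\to\cC_\nu$. Isomorphisms of $G$-local systems preserve the gradings.
\end{lemma}

\begin{proof}
Let $L$ be the identity component of the centralizer of $\rho_{\bar A}$. It is generated by $T$ and the root subgroups with $\alpha(\bar A)=0$. By Lemma \ref{lem:good}, it preserves each $V_a$.

Suppose that $g\in G$ conjugates $\rho_{\bar A}$ to $\rho_{\zeta\bar A}$, with $\zeta\in\mu_m$. Then $T$ and $g^{-1}Tg$ are maximal tori of $L$. So $g\in\dot wL$ for some $w\in W$, and $w\bar A=\zeta\bar A$. Hence $wA=\zeta A$, and $gV_a=V_{\zeta^{-1}a}$. Taking $\zeta=1$ proves the last assertion. Taking $g=\rho(\sigma)^{-1}$ and using \eqref{eq:conj} gives $\rho(\sigma)V_a=V_{\theta(\sigma)a}$. Clearly $P$ acts on $V_a$ through $\psi_{\bar a}$.

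It remains to find a graded stable lattice. After a conjugation, $\rho$ takes values in $G(\cO)$ for some $\cO$ \cite[Theorem 4.8]{BHKT}. The group $\rho(P)$ is finite of order prime to $\ell$. So the identity component of its centralizer in $G_\cO$ is a reductive group scheme \cite[A.8.10, A.8.12]{CGP}. After enlarging $\cO$, this group scheme has a split maximal torus $T'$.

Since $L$ preserves the grading and its maximal tori are conjugate, each $V_a$ is a sum of weight spaces of $T'$. A $G_\cO$-stable lattice in $V$ is the direct sum of its weight spaces for $T'$. It is therefore graded, and it is stable under $\rho$.
\end{proof}

The next lemma is known \cite{St}; we recall the proof.

\begin{lemma}\label{lem:jordan}
Two elements of $G(\CC)$ with the same Jordan form in every representation are conjugate.
\end{lemma}

\begin{proof}
Write $g=g_sg_u$, and let $\chi$ be a Jacobson--Morozov cocharacter of $g_u$ in $Z_G(g_s)^\circ$. We may assume that $g_s$ and the image of $\chi$ lie in $T$. The Jordan forms of $g$ determine all traces of $g_s\chi(v)$ for $v\in\CC^\times$, and hence its $W$-orbit.

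If $g'$ has the same Jordan forms, then a single element of $W$ carries $g_s\chi(v)$ to $g'_s\chi'(v)$ for infinitely many $v$, hence for all $v$. So we may assume $g_s=g'_s$ and $\chi=\chi'$. By Mal'cev's theorem, $g_u$ and $g'_u$ are then conjugate in $Z_G(g_s)^\circ$.
\end{proof}

\begin{theorem}\label{thm:G}
Composing the functors of Lemma \ref{lem:grading} and Theorem \ref{thm:tannaka} defines a functor $\rho\mapsto\nabla(\rho)$ with all the properties stated in Theorem \ref{thm:main}.
\end{theorem}

\begin{proof}
An exact tensor functor $\Rep(G)\to\Conn$ is a $G$-connection which is regular singular at $0$. By full faithfulness, isomorphisms $\nabla(\rho)\cong\nabla(\rho')$ correspond to isomorphisms of the tensor functors to $\cC_\nu$. By Lemma \ref{lem:grading}, these are the isomorphisms $\rho\cong\rho'$.

Property (1) follows from Theorem \ref{thm:tannaka}(1) and Lemma \ref{lem:jordan}. Property (2) is Theorem \ref{thm:tannaka}(2).

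Let $q$ be the $\mathrm{Lie}(T)$-valued irregular type of $\nabla(\rho)$ in a Levelt--Turrittin form. In every representation, the multiset of exponents $\lambda(q)$ equals that of the $\lambda(A)x^\nu$. Hence $q=A'x^\nu$, where $A'$ has the same eigenvalues as $A$ in every representation. So $A'$ is $W$-conjugate to $A$.

Finally, the image of $\nabla$ is closed under subobjects. So $\nabla$ identifies the Tannakian categories generated by the two tensor functors. The subobjects of $V$ in $\cC_\nu$ are the $\rho$-stable graded subspaces, and a subspace is graded exactly when it is $T_A$-stable. By Chevalley's theorem, the Tannaka group is the Zariski closure of the group generated by $T_A$ and the image of $\rho$. This proves (3), up to conjugation in $G$.
\end{proof}

\subsection{Large characteristic}
As in the tame case, we do not describe the image of $\nabla$ for a given $p$. A given connection does lie in the image for large $p$, by an argument in the spirit of \cite[Ch.~14]{KaESDE}.

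\begin{prop}\label{prop:large}
Let $\cN$ be a $G$-connection, regular singular at $0$, with irregular class $Ax^\nu$ for some $A\in X_*(T)\otimes\overline\QQ$. For almost all $\ell$ there is a choice of $\iota$ with the following property. For almost all $p$, the element $A$ lies in $\frt_R$ and is a good lift of $\bar A$, and $\cN\cong\nabla(\rho)$ for some $\rho$ of wild type $\bar Ax^\nu$.
\end{prop}

\begin{proof}
Let $V$ be a faithful representation. We have $[m]^*[d]_*V(\cN)=\Four_\CC(\cG)$ for some $\cG\in\textup{Sh}_0$, which is lisse outside the set $\Sigma$ of eigenvalues of $A$ on $V$. The monodromy of $\cG$ is defined over a finitely generated subring of $\CC$. For almost all $\ell$, that ring embeds in some $\cO$ by Noether normalization. Choose $\iota$ accordingly. The closure of the monodromy group in $\GL_n(\cO)$ then has order divisible by only finitely many primes.

For almost all $p$, this order is prime to $p$, the element $A\in\frt_R$ is a good lift, and the points of $\Sigma$ have distinct reductions. By Grothendieck's theorem \cite[XIII]{SGA1}, the generic part of $\cG$ extends to a lisse sheaf on $U$. Extend it along each section by the saturated lattice in the stalk of $\cG$. The result is ULA over $S$, so its special fibre has no cohomology. It is therefore unfolded.

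Thus $[m]^*[d]_*V(\cN)$ lies in the image of $\cC_1$. By full faithfulness, its equivariant structure and its module structure come from $\cC_1$ as well. So $V(\cN)$ lies in the image of $\cC_\nu$. This image is closed under tensor products, duals and subquotients. Hence $\cN$ factors through a tensor functor $\Rep(G)\to\cC_\nu$.

Forgetting the grading gives $\rho$. The grading is defined by an element of $\frt_R$, and comparing exponents shows that this element is $W$-conjugate to $A$. So $\rho$ has wild type $\bar Ax^\nu$, and $\nabla(\rho)\cong\cN$.
\end{proof}

\section{Physical rigidity and the Deligne--Simpson problem}\label{s:rigid}

From now on $G$ is simple and the wild type $\bar Ax^\nu$ is isoclinic. By Lemma \ref{lem:good} it has a good lift $A$. This lift has trivial stabilizer in $W$, so it is regular.

\subsection{Braid varieties}
By \cite[\S\S3.6, 4.2]{HJ}, the $G$-connections with irregular class $Ax^\nu$ which are regular singular at $0$ are the complex points of a braid stack $\cM(\beta_\nu)$. The braid is $\beta_\nu=\tilde w^d$ for a suitable regular element $w$ of order $m$ \cite[\S3.2]{KW}. Write $\cM(\beta_\nu,C)$ for the locus where the monodromy at $0$ lies in the class $C$. Theorem \ref{thm:G} now reads as follows.

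\begin{cor}\label{cor:braid}
For $p\nmid dm$, the groupoid of $G$-local systems of isoclinic wild type $\bar Ax^\nu$ with monodromy in $C$ at $0$ is a full subgroupoid of $\cM(\beta_\nu,C)(\CC)$.
\end{cor}

\subsection{Physical rigidity}
\begin{cor}\label{cor:rigid}
Let $p\nmid dm$. In each of the four cases of Theorem \ref{thm:introrigid}, there is at most one isomorphism class of $G$-local systems of wild type $\bar Ax^\nu$ with monodromy in $C$ at $0$. For $\nu=1/h$, the monodromy at $0$ is always regular.
\end{cor}

\begin{proof}
By Corollary \ref{cor:braid}, it suffices to know that $\cM(\beta_\nu,C)(\CC)$ has at most one isomorphism class. For $\nu=1/h$, the stack $\cM(\beta_\nu)$ is a quotient of Steinberg's cross-section, which consists of regular elements, and each regular class gives a single point \cite[\S\S5.2--5.3]{HJ}. Cases (2) and (3) are proved in \cite[\S\S5.4--5.5]{HJ}, and case (4) in \cite[\S3.4]{KW}.
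\end{proof}

Suppose $p\nmid|W|$. By \cite[Theorem 2, Corollary 2.15]{HNY}, the Kloosterman sheaves constructed there send wild inertia at $\infty$ into $T$ and a generator of tame inertia to a Coxeter element, and every root has break $1/h$. After pullback by $x=u^h$, each character of $T$ thus has Swan conductor at most $1$, and each root has Swan conductor $1$. So the wild type is $\bar Ax^{1/h}$, and no root vanishes on $\bar A$. Since $p\nmid|W|$, the stabilizer of $\bar A$ is generated by reflections, and hence it is trivial.

By Corollary \ref{cor:rigid}, any $G$-local system with the same local monodromies as a Kloosterman sheaf is geometrically isomorphic to it. This is \cite[Conjecture 7.1]{HNY}.

\subsection{The Deligne--Simpson problem}
Let $m$ be a regular number of $W$. By \cite[Theorem 1]{KW}, which completes \cite{JY}, there is a unipotent class $C_\nu$ with the following property: for a unipotent class $C$, the stack $\cM(\beta_\nu,C)$ is non-empty if and only if $C_\nu\subset\overline C$.

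\begin{cor}\label{cor:DS}
Let $C$ be a unipotent class.
\begin{enumerate}
\item If $p\nmid dm$ and some $G$-local system of isoclinic wild type $\bar Ax^\nu$ has monodromy in $C$ at $0$, then $C_\nu\subset\overline C$.
\item Suppose $C_\nu\subset\overline C$, and let $Ax^\nu$ be an irregular class with $A\in X_*(T)\otimes\overline\QQ$ regular. For almost all $\ell$ and, given $\ell$, for almost all $p$, there is a $G$-local system of wild type $\bar Ax^\nu$ with monodromy in $C$ at $0$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Corollary \ref{cor:braid}. For (2), apply Proposition \ref{prop:large} to a point of $\cM(\beta_\nu,C)$. Unipotent classes are labelled by weighted Dynkin diagrams, so the class obtained does not depend on $\iota$.
\end{proof}

\end{document}
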